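\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bj}{\mathbf j}
\newcommand{\ind}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bw}{\bar w}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\coloneqq}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
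\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Absence of temperature chaos and the flow of Gibbs measures for the variable-speed branching Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study particles sampled at several temperatures from one variable-speed branching Brownian motion, the continuous-time form of the continuous random energy model. We first show that there is no temperature chaos, for any speed profile: every limit of the mean two-temperature overlap distribution is equivalent to the Parisi measure of the higher temperature. We then find the joint limit at any number of temperatures in the phase of continuous replica symmetry breaking. The genealogy is a Bolthausen--Sznitman coalescent which each particle enters at its own temperature, and the free energy has independent log-stable increments in the temperature. The proofs combine Ghirlanda--Guerra identities with a monotonicity property of the F-KPP equation, and do not use the extremal process.
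\end{abstract}

\section{Introduction}

\subsection{Overview}

In the variable-speed branching Brownian motion (BBM), particles split in two at rate one and diffuse up to a horizon $t$, with a variance that depends on the fraction of the horizon already elapsed. The model goes back to Derrida and Spohn \cite{DS}, and it is the continuous-time form of the continuous random energy model (CREM) of Bovier and Kurkova \cite{BK}. Let $\N_t$ be the population at time $t$ and $x_u(t)$ the position of $u\in\N_t$. The partition function and the Gibbs measure at inverse temperature $\beta>0$ are
\[
Z_{\beta,t}\de\sum_{u\in\N_t}\e^{\beta x_u(t)},\qquad
\G_{\beta,t}\de\frac1{Z_{\beta,t}}\sum_{u\in\N_t}\e^{\beta x_u(t)}\delta_u .
\]
When the variance decreases continuously, the generations freeze one after another as the system is cooled, and the overlap of two Gibbs samples ranges over an interval. This is full replica symmetry breaking (RSB). At a single temperature the CREM is well understood: Bovier and Kurkova \cite{BK,BK4} proved that the genealogy of the samples is a time change of the Bolthausen--Sznitman coalescent \cite{BS}. This is also the genealogy of Neveu's branching process \cite{Neveu,BLG}.

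The temperature chaos problem asks how the Gibbs measures at different temperatures are related. There is chaos if two samples taken at distinct temperatures have a vanishing overlap. Chaos was proved by Panchenko \cite{Pan} for generic even spin glasses, and recently by Aronow and Lopatto \cite{AL} for the Sherrington--Kirkpatrick (SK) model. A tree structure does not in itself prevent it, see Sasaki and Martin \cite{SM}. Absence of chaos was proved by Kurkova \cite{Kur} for the random energy model (REM), by Subag \cite{Sub} for pure spherical models at low temperature, by Pain and Zindy \cite{PZ} for the planar Gaussian free field, and by Bonnefont \cite{Bon} for the standard BBM. Finer results on the REM and the BBM are in \cite{DM,BPZ}. All these models have one step of RSB, and Bonnefont, Pain and Zindy \cite{BPZ} ask what happens with more steps. Under full RSB, absence of chaos is conjectured for some spherical models, see \cite{Riz,CP17}, where it is known at the level of the free energy \cite{Sub2}. That level is too coarse to decide the question, since a perturbation invisible in the free energy can create chaos \cite{CP17}.

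In this paper we prove that the variable-speed BBM is never chaotic, and we determine the joint law of its Gibbs measures in the continuous phase. As far as we know, this is the first model with full RSB for which absence of temperature chaos is established. It turns out that Neveu's process describes more than the geometry at one temperature: its time parameter is the logarithm of the inverse temperature.

Two methods are available at one temperature. The first goes through the extremal process, and it is the one extended to two temperatures in \cite{PZ,Bon}. It is poorly suited to decreasing variances, for which even the location of the maximum is delicate \cite{FZ,MZ}. The second uses the Ghirlanda--Guerra identities. Chen and Panchenko \cite{CP13} derived such identities for two temperatures, but they do not determine the law, and Bonnefont \cite{Bon} pointed out that it was unclear how to adapt this method. We supply the missing information. A particle is sampled at a random temperature, and we show that the early part of its path carries no information on that temperature. The reason is a rigidity phenomenon. The F-KPP equation orders the paths at different temperatures, the colder ones staying closer to the front. The Ghirlanda--Guerra identities say that they all meet the front equally often. These two facts are compatible only if the paths have asymptotically the same law.

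\subsection{Model and results}

Let $\sigma:[0,1]\to[0,\infty)$ be bounded, piecewise continuous and almost everywhere positive, and put $A(s)\de\int_0^s\sigma^2$. Fix $t>0$. We start from one particle at $0$. Particles split in two at rate $1$ and move at time $r\le t$ as independent Brownian motions of variance $\sigma(r/t)^2$ per unit time. For $u\in\N_t$, we write $x_u(r)$ for the position of its ancestor at time $r$. The overlap $q_t(u,v)$ is the time at which the lineages of $u$ and $v$ separate, divided by $t$, with $q_t(u,u)\de1$. Given the tree, $x_u(t)$ and $x_v(t)$ have covariance $tA(q_t(u,v))$. The standard BBM is the case $\sigma\equiv1$.

Let $\hat A$ be the concave hull of $A$. Its right derivative satisfies $0<\hat A'\le\sup\sigma^2$ on $[0,1)$. Define
\[
b(s)\de\sqrt{2/\hat A'(s)}\quad(s<1),\qquad b(1)\de\infty,\qquad
s(\lambda)\de\inf\{s\in[0,1]:b(s)\ge\lambda\}.
\]
Thus $b(s)$ is the inverse temperature at which generation $st$ freezes. The function $b$ is non-decreasing and right-continuous, and $s(\lambda)\le s$ if and only if $\lambda\le b(s)$. The \emph{Parisi measure} $\mu_\beta$ is the probability measure on $[0,1]$ given by
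\[
\mu_\beta([0,s])\de\frac{b(s)\wedge\beta}{\beta}.
\]
It is the limiting mean overlap distribution at one temperature, see \cite{BK} for the CREM and \eqref{mass} below. The top of its support is $s(\beta)$. Our first result concerns
\[
\mu^t_{\beta,\beta'}\de\E\big[\G_{\beta,t}\otimes\G_{\beta',t}(q_t(u,v)\in\cdot)\big].
\]

\begin{thm}\label{thm1}
Let $0<\beta<\beta'$. Every limit point of $\mu^t_{\beta,\beta'}$ as $t\to\infty$ has the same null sets as $\mu_\beta$. In particular, if $\beta>b(0)$ there is no temperature chaos: $s(\beta)>0$ and
\[
\liminf_{t\to\infty}\mu^t_{\beta,\beta'}\big((a,1]\big)>0\qquad\text{for every }a<s(\beta).
\]
\end{thm}

We call $\beta$ \emph{regular} if $\mu_\beta$ has no atom at $s(\beta)$. Equivalently, $s(\lambda)<s(\beta)$ for all $\lambda<\beta$, or again $b$ takes values smaller than $\beta$ and arbitrarily close to it. If $\sigma$ is continuous and decreasing, then $b=\sqrt2/\sigma$ on $[0,1)$, and every $\beta$ with $\sqrt2/\sigma(0)<\beta\le\sqrt2/\sigma(1)$ is regular. If moreover $\sigma(1)=0$, this is the whole low-temperature phase.

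Let $\beta_1<\dots<\beta_n$ and let $\bj=(j_1,\dots,j_k)$ be a list of elements of $\{1,\dots,n\}$, called \emph{types}. We define a coalescent in which a level $\lambda$ decreases from $\beta_n$ to $0$. Lineage $i$ is added when $\lambda=\beta_{j_i}$. When $m$ lineages are present, each given set of $d\ge2$ of them merges at the Bolthausen--Sznitman rate
\[
\frac{(d-2)!\,(m-d)!}{(m-1)!}
\]
per unit of the time $-\log\lambda$. Let $\Lambda_{ii'}$ be the level at which lineages $i$ and $i'$ merge.

\begin{thm}\label{thm2}
Let $\beta_1<\dots<\beta_n$ and assume that $\beta_1,\dots,\beta_{n-1}$ are regular.
\begin{enumerate}
\item For every $\bj$, under $\E[\G_{\beta_{j_1},t}\otimes\dots\otimes\G_{\beta_{j_k},t}]$,
\[
\big(q_t(u_i,u_{i'})\big)_{i<i'}\xrightarrow[t\to\infty]{\mathrm{(d)}}\big(s(\Lambda_{ii'})\big)_{i<i'} .
\]
\item There are deterministic $\kappa_j(t)>0$ such that
\[
\bigg(\kappa_j(t)\,\frac{Z_{\beta_{j+1},t}}{Z_{\beta_j,t}^{\,\beta_{j+1}/\beta_j}}\bigg)_{1\le j<n}\xrightarrow[t\to\infty]{\mathrm{(d)}}(S_j)_{1\le j<n},
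\]
where the $S_j$ are independent and $\E[\e^{-zS_j}]=\exp(-z^{\beta_j/\beta_{j+1}})$ for $z\ge0$.
\end{enumerate}
\end{thm}

Part (ii) is the transition rule of Neveu's process at the times $\log\beta_j$. Part (i) describes the genealogy of individuals sampled from its population at those times. At two temperatures we obtain the following.

\begin{cor}\label{cor}
Let $\beta$ be regular and $\beta'>\beta$. Then $\mu^t_{\beta,\beta'}\to\mu_\beta$. Moreover, if $a\in(0,s(\beta))$ is a continuity point of $b$, then
\[
\G_{\beta,t}\otimes\G_{\beta',t}(q_t(u,v)>a)\xrightarrow[t\to\infty]{\mathrm{(d)}}\sum_{m\ge1}V'_m\,V_{I_m}.
\]
Here $V$ and $V'$ are independent Poisson--Dirichlet sequences of parameters $(b(a)/\beta,0)$ and $(\beta/\beta',0)$, and given these the $I_m$ are i.i.d.\ with law $V$.
\end{cor}

\begin{rem}
Cooling one of the two samples thus leaves the mean overlap distribution unchanged. This is false for the REM \cite[Theorem 1.1]{BPZ}. The limits in Theorem \ref{thm2} depend on $\sigma$ only through $\hat A$. Without regularity, correlations invisible in $\hat A$ do matter, as the comparison of the BBM with the REM in \cite{Bon} shows. We do not identify the limit in that case (see however Remark \ref{rem:atom}), and we do not settle the comparison of finite-step models asked for in \cite[Open question 1.4]{BPZ}.
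\end{rem}

\subsection{Organization of the paper}

Section \ref{s2} introduces the sampling measures used throughout and proves Theorem \ref{thm1}. Section \ref{s3} proves Theorem \ref{thm2} and Corollary \ref{cor}. Two estimates are postponed: a law of large numbers for the path of a Gibbs sample to Appendix \ref{aLLN}, and bounds on the F-KPP equation to Appendix \ref{aKPP}.

\section{Proof of Theorem \ref{thm1}: absence of temperature chaos}\label{s2}

We fix $\beta_1<\dots<\beta_n$, with no regularity assumption in this section. The constants $c,C$ depend only on the $\beta_j$, on $\sup\sigma$ and on the number of sampled particles.

\subsection{Sampling at a random temperature}

For $y\in\R^n$ and $x\in\R$, put $T_j(x)\de\e^{\beta_j(y_j-x)}Z_{\beta_j,t}$ and $T\de\sum_jT_j$. To a list of types $\bj$ we attach a measure $J^\bj=J^\bj_{t,y}$. It acts on functions $F$ of the BBM, of a height $x$ and of $k$ particles by
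\begin{equation}\label{defJ}
J^\bj(F)\de\E\int_\R\e^{-T(x)}\sum_{u_1,\dots,u_k\in\N_t}F\,\prod_{i=1}^k\beta_{j_i}\e^{\beta_{j_i}(x_{u_i}(t)+y_{j_i}-x)}\dd x .
\end{equation}
We write $J^{\bj,l}$ when a particle of type $l$ is appended, and $J^{\bj,+}\de\sum_lJ^{\bj,l}$. We abbreviate $q_{ii'}\de q_t(u_i,u_{i'})$, $q\de q_{12}$ and $\G^\bj\de\bigotimes_i\G_{\beta_{j_i},t}$.

Put $\pi_j=\pi^t_j(y)\de J^j(1)$. Since $-T'=\sum_j\beta_jT_j$, these numbers sum to $1$. To interpret them, take independent standard Gumbel variables $\Gamma_j$ and let
\begin{equation}\label{defM}
M_j\de\beta_j^{-1}(\log Z_{\beta_j,t}+\Gamma_j).
\end{equation}
Given the BBM, $M_j+y_j$ has distribution function $\e^{-T_j}$. Hence $\pi_j$ is the probability that $M_j+y_j$ is the largest of the $M_l+y_l$.

\begin{lem}\label{basic}
Let $f\ge0$ be a function that does not depend on $x$.
\begin{enumerate}
\item If each type $j$ occurs $k_j\ge1$ times in $\bj$, then, with $y_n=0$,
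\[
\int_{\R^{n-1}}J^\bj(f)\dd y_1\cdots\mathrm dy_{n-1}=\E[\G^\bj(f)]\,\prod_{j=1}^n\beta_j^{k_j-1}(k_j-1)!\,.
\]
\item $J^{\bj,+}(f)=(\sum_i\beta_{j_i})J^\bj(f)$ if $f$ does not involve $u_{k+1}$. Also $\partial_{y_l}\pi_j=-J^{j,l}(1)$ for $l\ne j$, and $\sum_l\partial_{y_l}\pi_j=0$.
\item $J^\bj(f)\le C\,\E[\G^\bj(f)]$.
\item If $0\le F\le1$ involves only the BBM, $x$ and a non-empty subfamily $\bj'$ of the particles, then $J^\bj(F)\le C\,J^{\bj'}(F)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $J^\bj(f)=\E[\G^\bj(f)\int\e^{-T}\prod_i\beta_{j_i}T_{j_i}\dd x]$. For (i), use the variables $y_j-x$, $1\le j\le n$, in which the integral factorizes. For (ii), the $x$-derivative of the integrand has zero integral, and we may differentiate in $y$ under the integral. Next, $\beta_jT_j\le-T'\le\beta_nT$. So the inner integral is at most $\beta_n^{k-1}(k-1)!$, which is (iii), and $T$ has bounded moments under every $J^{\bj'}$. Summing over the particles outside $\bj'$ gives a factor at most a power of $\beta_nT$, and (iv) follows from the Cauchy--Schwarz inequality.
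\end{proof}

\subsection{Ghirlanda--Guerra identities}

The only input on the scale of the free energy is the following result, proved in Appendix \ref{aLLN}.

\begin{prop}\label{LLN}
For $\beta>0$ and $a\in[0,1]$, we have $x_u(at)/t\to\int_0^a\sigma^2(b\wedge\beta)$ in $L^1$ under $\E[\G_{\beta,t}]$.
\end{prop}

Call a sequence of pairs $(t,y)$ \emph{convergent} if $t\to\infty$ and, for every $\bj$, the image of $J^\bj$ under the array $(q_{ii'})$ converges weakly to a measure $\J^\bj$. The limit of $\pi_j$ is then still denoted $\pi_j$. Every sequence with $t\to\infty$ has a convergent subsequence. The next identities are a form of those in \cite{CP13}.

\begin{prop}\label{GG}
Along a convergent sequence, for every bounded function $f$ of the overlaps of the first $k$ particles, every $i\le k$ and every $s\in[0,1)$,
\begin{equation}\label{gg}
\J^{\bj,+}\big(f\,\ind_{q_{i,k+1}>s}\big)=\J^\bj\Big(f\,\Big[\sum_{m=1}^k\beta_{j_m}\ind_{q_{im}>s}-b(s)\wedge\beta_{j_i}\Big]\Big).
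\end{equation}
\end{prop}

\begin{proof}
We may take $f$ continuous. Given the tree, $x_{u_i}(at)$ and $x_v(t)$ have covariance $tA(a\wedge q_t(u_i,v))$. Gaussian integration by parts in \eqref{defJ} therefore gives
\[
\frac1tJ^\bj\big(f\,x_{u_i}(at)\big)=\sum_{m=1}^k\beta_{j_m}J^\bj\big(fA(a\wedge q_{im})\big)-J^{\bj,+}\big(fA(a\wedge q_{i,k+1})\big).
\]
By Proposition \ref{LLN} and Lemma \ref{basic}(iii), the left side tends to $\J^\bj(f)\int_0^a\sigma^2(b\wedge\beta_{j_i})$. Now $A(a\wedge q)=\int_0^a\sigma(s)^2\ind_{q>s}\dd s$. Hence the difference $D(s)$ of the two sides of \eqref{gg} satisfies $\int_0^a\sigma^2D=0$ for all $a$. As $D$ is right-continuous and $\sigma>0$ almost everywhere, $D=0$.
\end{proof}

For $k=1$, this says that the image of $\J^{j,+}$ under $q$ is $\beta_j\pi_j\mu_{\beta_j}$. Arguing along subsequences, we obtain
\begin{equation}\label{mass}
\sup_{y\in\R^n}\big|J^{j,+}(\varphi(q))-\beta_j\pi_j\,\mu_{\beta_j}(\varphi)\big|\xrightarrow[t\to\infty]{}0
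\end{equation}
for every bounded $\varphi$ that is continuous $\mu_{\beta_j}$-almost everywhere.

\subsection{The sampled particle and the F-KPP front}

Let $w(r,x)$ be the expectation of $\e^{-T(x)}$ for the process started at time $r$ from one particle at $0$. It increases from $0$ to $1$ in $x$ and has bounded $x$-derivatives of all orders. Put
\[
\bw\de1-w,\quad p_j\de-\partial_{y_j}w,\quad p\de\sum_jp_j=\partial_xw,\quad h_j\de\frac{p_j}p,\quad\theta_j\de-\partial_x\log p_j .
\]
Let $\cL\de\partial_r+\frac12\sigma(r/t)^2\partial_x^2$. McKean's representation \cite{McK} gives, away from the jumps of $\sigma$,
\begin{equation}\label{kpp}
\cL w=w\bw,\qquad \cL p_j=(1-2w)p_j .
\end{equation}
The following bounds are proved in Appendix \ref{aKPP}. From now on, $c$ is the constant that appears in them.

\begin{prop}\label{front}
There is $c>0$ such that, for all $t,y,r,x$:
\begin{enumerate}
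\item $c\,w\bw\le p\le\beta_nw\log(1/w)\le\beta_n\bw$;
\item $c-4\beta_n\log(1/w)\le\theta_j\le\beta_n$;
\item if $j<l$, then $p_j/p_l$ is non-decreasing in $x$.
\end{enumerate}
\end{prop}

Let $\bP\de\sum_jJ^j$, with expectation $\bE$. It is a probability measure under which we have a BBM, a height $x$, a particle $u$ and a type. Put $Y_r\de x-x_u(r)$. Let $\mathcal H_r$ be generated by $x$, the BBM up to time $r$ and the ancestor of $u$ at time $r$. For $\mathcal H_r$-measurable $F$, the branching property gives
\begin{equation}\label{spine}
J^j(F)=\E\int_\R\sum_{v\in\N_r}F\;p_j(r,x-x_v(r))\prod_{v'\in\N_r\setminus\{v\}}w(r,x-x_{v'}(r))\dd x .
\end{equation}
We draw three consequences. First,
\begin{equation}\label{type}
\bP(\text{the type is }j\mid\mathcal H_r)=h_j(r,Y_r).
\end{equation}
Second, given the BBM up to time $r$, the height $x$ has distribution function $\prod_vw(r,\cdot-x_v(r))$. This product, evaluated at $x$, is therefore uniform on $(0,1)$. It is at most $w(r,Y_r)$, so
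\begin{equation}\label{unif}
\bP\big(w(r,Y_r)\le\eps\big)\le\eps .
\end{equation}
Third, consider two particles of types $j$ and $l$. If they separate at time $r<t$, the factor $p_j$ in \eqref{spine} is replaced by $2p_jp_l\dd r$, because a branching occurs at rate $1$ and there are two ways to assign the children. If they coincide, it is replaced by $p_jp_l/w$ at $r=t$. Let $\tau$ be Lebesgue measure on $[0,t]$ plus a unit mass at $t$. Let $g\de2p$ for $r<t$ and $g\de p/w$ for $r=t$. Then
\begin{equation}\label{pair}
J^{j,l}(\varphi(q))=\int\varphi(r/t)\,\bE\big[(h_jh_lg)(r,Y_r)\big]\,\tau(\mathrm dr),\qquad p\le g\le\frac{2p}w .
\end{equation}

\subsection{End of the proof}\label{end1}

Take $n=2$, $\beta_1=\beta$ and $\beta_2=\beta'$. The next lemma shows that a particle of type $1$ cannot meet only particles of its own type.

\begin{lem}\label{cross}
For all $\eps,\eps'\in(0,1)$ there is $\eta>0$ with the following property. For all $t,y$ with $\pi_2\ge\eps$ and all measurable $\varphi:[0,1]\to[0,1]$,
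\[
J^{1,2}(\varphi(q))\ge\eta\,\big(J^{1,+}(\varphi(q))-\eps'\big).
\]
\end{lem}

\begin{proof}
Fix $r$ and omit it from the notation. We claim that, for $\eta\le\eps/2$ small enough in terms of $\eps$, $\eps'$ and the constants,
\begin{equation}\label{claim}
h_2(x)<\eta\quad\Longrightarrow\quad g(x)\le\frac{\eps'}{\beta_2}\,\bE[(h_2g)(Y)] .
\end{equation}
The function $h_2$ is continuous and non-increasing, and $\bE[h_2(Y)]=\pi_2\ge\eps$. So if $h_2(x)<\eta$, there is $x'<x$ with $h_2(x')=\eps/2$. By \eqref{unif},
\[
\bE\big[h_2(Y);\,Y\le x',\,w(Y)\ge\eps/4\big]\ge\eps-\eps/2-\eps/4=\eps/4 .
\]
Hence $w(x')\ge\eps/4$, and Proposition \ref{front}(i) gives $\bE[(h_2g)(Y)]\ge c(\eps/4)^2\,\bw(x')$.

On $[x',\infty)$, the slope $\theta_2-\theta_1$ of $\log(p_1/p_2)$ is at most $\beta_2+4\beta_2\log(4/\eps)$. This function is at most $\log(2/\eps)$ at $x'$ and at least $\log(1/(2\eta))$ at $x$. Thus $x-x'\ge K$, where $K=K(\eps,\eta)\to\infty$ as $\eta\to0$. On the same half-line, $-\partial_x\log\bw=p/\bw\ge c\eps/4$. Therefore
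\[
g(x)\le\frac{8\beta_2}\eps\,\bw(x)\le\frac{8\beta_2}\eps\,\e^{-c\eps K/4}\,\bw(x'),
\]
which proves \eqref{claim}. It follows that
\[
\bE[h_1h_2g]\ge\eta\,\bE[h_1g;\,h_2\ge\eta]\ge\eta\Big(\bE[h_1g]-\frac{\eps'}{\beta_2}\bE[h_2g]\Big).
\]
Integrate against $\varphi(r/t)\tau(\mathrm dr)$, and use \eqref{pair} together with $J^{2,+}(1)\le\beta_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Set $y_2=0$. As a function of $y_1$, $\pi_1$ increases from $0$ to $1$. By Lemma \ref{basic},
\[
\pi_1'=J^{1,2}(1)\le\beta,\qquad\mu^t_{\beta,\beta'}(\varphi)=\int_\R J^{1,2}(\varphi(q))\dd y_1 .
\]
For $\eps<1/2$ let $I_\eps\de\{y_1:\eps\le\pi_1\le1-\eps\}$. The interval $I_{1/3}$ has length at least $1/(3\beta)$. On $I_\eps$ we have $J^{1,+}(1)\ge\beta\eps$, so Lemma \ref{cross} with $\varphi=1$ bounds $\pi_1'$ from below. Hence $I_\eps$ has length at most a constant $C_\eps$ independent of $t$. Finally, the integral of $J^{1,2}(1)$ outside $I_\eps$ equals $2\eps$.

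Let $\mu$ be a limit point and let $\varphi:[0,1]\to[0,1]$ be continuous. Using \eqref{mass}, Lemma \ref{cross} on $I_{1/3}$ and $J^{1,2}\le J^{1,+}$ on $I_\eps$, we get
\[
\frac{\eta}{3\beta}\Big(\frac\beta3\,\mu_\beta(\varphi)-\eps'\Big)\le\mu(\varphi)\le C_\eps\,\beta\,\mu_\beta(\varphi)+2\eps,
\]
where $\eta=\eta(\eps')>0$. By approximation in $L^1(\mu+\mu_\beta)$, the same holds for the indicator of a Borel set $B$. If $\mu_\beta(B)>0$, a small $\eps'$ gives $\mu(B)>0$. If $\mu_\beta(B)=0$, letting $\eps\to0$ gives $\mu(B)=0$. The last assertion follows because $(a,1]$ is open in $[0,1]$ and is charged by $\mu_\beta$.
\end{proof}

\section{Proof of Theorem \ref{thm2}: the joint law in the continuous phase}\label{s3}

Proposition \ref{GG} says where a new particle attaches to the genealogy of the previous ones, but not what its type is. We find the type in Subsection \ref{forget}, solve the resulting recursion in Subsection \ref{ident}, and integrate over $y$ in the last two subsections.

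\subsection{The path does not reveal the temperature}\label{forget}

Let $\bP_j\de J^j/\pi_j$, with expectation $\bE_j$. We first check that a particle with few branchings near time $r$ is unlikely to be at the front at time $r$.

\begin{lem}\label{away}
For $r\le t-1$, we have $J^l(\bw(r,Y_r))\le C\,J^{l,+}(r\le tq\le r+1)^{1/2}$.
\end{lem}

\begin{proof}
Let $\phi(r)$ be the left side and let $B$ be distributed as the path of one particle. In the many-to-one lemma the distinguished lineage branches at rate $2$, and each subtree leaving it contributes a factor $w$ to \eqref{spine}. Hence
\[
\phi(r)=\int_\R\E\Big[\e^{\int_0^r(2w-1)(r',x-B_{r'})\dd r'}\,(p_l\bw)(r,x-B_r)\Big]\dd x .
\]
By \eqref{kpp}, $(\cL+2w-1)(p_l\bw)=p_l(-w\bw+\sigma^2\theta_lp)$. The factor multiplying $p_l$ is bounded. By Proposition \ref{front} it is at least $-C\bw$, since $\theta_lp\ge-4\beta_n^2w\log^2w\ge-C\bw$. It\^o's formula gives $\phi'\ge-C\phi$ almost everywhere, so $\phi(r)\le C\int_r^{r+1}\phi$.

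For $\eta>0$, \eqref{unif} and Proposition \ref{front}(i) give $\phi(r')\le\eta+J^l(p(r',Y_{r'}))/(c\eta)$. By \eqref{pair}, $2\int_r^{r+1}J^l(p(r',Y_{r'}))\dd r'\le J^{l,+}(r\le tq\le r+1)$. It remains to optimize over $\eta$.
\end{proof}

Define $w_0\in(0,1)$ by $4\beta_n\log(1/w_0)=c/2$. The next lemma is a strict form of Chebyshev's inequality for monotone functions.

\begin{lem}\label{strict}
For every $\delta\in(0,1)$ there are $\eps,\gamma>0$ such that the following holds for all $t,y,r$ and $j<l$. Suppose that the laws of $Y_r$ under $\bP_j$ and $\bP_l$ are at total variation distance at least $\delta$, and that $\bP_l(w(r,Y_r)<w_0)\le\eps$. Then
\[
\bE_j[p(r,Y_r)]\le(1-\gamma)\,\bE_l[p(r,Y_r)] .
\]
\end{lem}

\begin{proof}
We omit $r$. Put $\rho\de1-\e^{-c\delta/(4\beta_n)}$ and $\eps\de\delta^2\rho/16$. The density of the first law with respect to the second is $L=\pi_lp_j/(\pi_jp_l)$. It is continuous and non-decreasing, and $\bE_l[(1-L)_+]\ge\delta$. So there are $x_1<x_*$ with $L(x_1)=1-\delta/2$ and $L(x_*)=1$, and $\bP_l(Y<x_1)\ge\delta/2$. Define $x_0$ by $w(x_0)=w_0$. Then $\bP_l(x_0\le Y<x_1)\ge\delta/4$, and in particular $x_0<x_1$.

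On $[x_0,\infty)$, all the $\theta_i$ lie in $[c/2,\beta_n]$. Thus $\log p$ has slope at most $-c/2$ and $\log L$ has slope at most $\beta_n$. It follows that $x_*-x_1\ge\delta/(2\beta_n)$ and $p(x_*)\le(1-\rho)p(x_1)$. Let $H\de\bE_l[p(Y);Y<x_1]$. Then
\[
p(x_*)\le p(x_1)\le4H/\delta,\qquad\bE_l[p(Y)]\le H+p(x_1)\le5H/\delta .
\]
The function $(1-L)(p-p(x_*))$ is non-negative on $[x_1,\infty)$. It is at least $\delta\rho p/2$ on $[x_0,x_1)$, and at least $\delta p/2-p(x_*)$ on $(-\infty,x_0)$. Since $\bE_l[1-L]=0$,
\[
\bE_l[p]-\bE_j[p]=\bE_l\big[(1-L)(p-p(x_*))\big]\ge\frac{\delta\rho}2H-\eps\,p(x_*)\ge\frac{\delta\rho}4H\ge\frac{\delta^2\rho}{20}\,\bE_l[p].\qedhere
\]
\end{proof}

We can now prove the key statement.

\begin{prop}\label{key}
Let $j<l$ and $a\in(0,1)$. Assume that $b$ takes infinitely many values smaller than $\beta_j$ on $(a,1)$, which is the case if $\beta_j$ is regular and $a<s(\beta_j)$. Then
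\[
\sup_{y\in\R^n}\bE\big[|\pi_lh_j-\pi_jh_l|(at,Y_{at})\big]\xrightarrow[t\to\infty]{}0 .
\]
\end{prop}

\begin{proof}
By \eqref{type}, $r\mapsto\bE[|\pi_lh_j-\pi_jh_l|(r,Y_r)]$ is the $L^1$ norm of a martingale, hence non-decreasing. It equals $2\pi_j\pi_l$ times the total variation distance in Lemma \ref{strict}. Suppose that it is at least $2\delta$ at $r=at$ along some sequence $(t,y)$ with $t\to\infty$. Then $\pi_j,\pi_l\ge\delta$, and this distance is at least $\delta$ for all $r\ge at$. Let $\eps,\gamma$ be given by Lemma \ref{strict}.

By assumption, for any $\eta>0$ there are continuity points $a<s_1<s_2<1$ of $b$ with
\[
0<b(s_2)-b(s_1)<\eta,\qquad b(s_2)<\beta_j .
\]
By \eqref{mass}, $J^{l,+}(s_1t\le tq\le s_2t+1)\le\eta$ for large $t$. Lemma \ref{away} and Markov's inequality then give, for all $r\in[s_1t,s_2t]$,
\[
\bP_l\big(w(r,Y_r)<w_0\big)\le\frac{C\sqrt\eta}{\delta(1-w_0)} .
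\]
Choose $\eta$ so that this is at most $\eps$. Lemma \ref{strict} applies at all these times. Integrating it and using \eqref{pair}, we get
\[
\pi_j^{-1}J^{j,+}(s_1\le q\le s_2)\le(1-\gamma)\,\pi_l^{-1}J^{l,+}(s_1\le q\le s_2).
\]
By \eqref{mass}, the left side tends to $b(s_2)-b(s_1)>0$ and the right side to $(1-\gamma)(b(s_2)-b(s_1))$. This is a contradiction.
\end{proof}

Let us transfer this to a particle added to $k$ others. Put $\hat q\de\max_{i\le k}q_{i,k+1}$, and let $f$ be a function of the overlaps with $|f|\le\ind_{\hat q\le a}$. On $\{\hat q\le a\}$, the ancestor $v$ of $u_{k+1}$ at time $at$ is not an ancestor of $u_1,\dots,u_k$, and $f$ depends on $u_{k+1}$ only through $v$. Integrating out the descendants of $v$, as in \eqref{spine}, gives
\[
J^{\bj,j}(f)=J^{\bj,+}\big(f\,h_j(at,x-x_{u_{k+1}}(at))\big).
\]
Lemma \ref{basic}(iv), applied to the last particle, now shows that under the assumption of Proposition \ref{key},
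\begin{equation}\label{swap}
\sup_y\big|\pi_lJ^{\bj,j}(f)-\pi_jJ^{\bj,l}(f)\big|\xrightarrow[t\to\infty]{}0 .
\end{equation}

\begin{rem}\label{rem:atom}
Suppose that $\sigma$ is continuous and strictly decreasing, and that $\beta'>\beta>\sqrt2/\sigma(1)$, so that $\beta$ is not regular. Then \eqref{swap} holds for all $a\in(0,1)$. Together with \eqref{mass}, it gives $J^{1,2}(q\le a)=b(a)\pi_1\pi_2+o(1)$ uniformly in $y$. Integrating over $I_\eps$ as in Subsection \ref{end1} and letting $\eps\to0$ shows that every limit point of $\mu^t_{\beta,\beta'}$ is proportional to $\mu_\beta$ on $[0,1)$. Only the mass of the atom at $1$ is left undetermined.
\end{rem}

\subsection{The limits of the sampling measures}\label{ident}

From now on $\beta_1,\dots,\beta_{n-1}$ are regular. Put $s_j\de s(\beta_j)$ for $j<n$ and $s_n\de\infty$, so that $s_1<\dots<s_n$. We call $\pi$ \emph{interior} if all its coordinates are positive.

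\begin{lem}
Along a convergent sequence with interior limit $\pi$, we have the equality of measures
\begin{equation}\label{rule}
\J^{\bj,l}=\frac{\pi_l\,\ind_{\hat q<s_l}}{\sum_m\pi_m\ind_{\hat q<s_m}}\,\J^{\bj,+}.
\end{equation}
\end{lem}

\begin{proof}
Let $j<n$. By \eqref{swap}, $\pi_l\J^{\bj,j}=\pi_j\J^{\bj,l}$ on the open set $\{\hat q<s_j\}$, for every $l>j$. It remains to see that $\J^{\bj,j}(\hat q\ge s_j)=0$. For $i\le k$ and $s<s_j$, Lemma \ref{basic}(iv) and \eqref{mass} give
\[
\J^{\bj,j}(q_{i,k+1}>s)\le C\limsup J^{j,+}(q\ge s)^{1/2}\le C\,\mu_{\beta_j}([s,1])^{1/2}.
\]
The right side tends to $0$ as $s\uparrow s_j$, because $\beta_j$ is regular.
\end{proof}

We now write down the solution of \eqref{gg} and \eqref{rule}. A \emph{genealogy} is a rooted tree with leaves $1,\dots,k$, in which leaf $i$ is at level $\beta_{j_i}$. Each internal vertex $v$ has $d_v\ge2$ children and a level $\lambda_v>0$ lower than theirs. An extra edge joins the root to level $0$. Put $\bar\pi(\lambda)\de\sum_{m:\beta_m>\lambda}\pi_m$. Let $K^\bj_\pi$ be the measure on genealogies whose density with respect to $\prod_v\mathrm d\lambda_v$, for each shape of the tree, is
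\begin{equation}\label{dens}
\prod_{i=1}^k\pi_{j_i}\;\prod_v(d_v-2)!\,\lambda_v^{d_v-2}\,\bar\pi(\lambda_v)^{1-d_v}.
\end{equation}
Let $\Lambda_{ii'}$ be the level of the last common ancestor of $i$ and $i'$. Let $\K^\bj_\pi$ be the image of $K^\bj_\pi$ under $q_{ii'}=s(\Lambda_{ii'})$, $i\ne i'$.

\begin{prop}\label{limit}
If $t\to\infty$ and $\pi^t(y)$ tends to an interior point $\pi$, then the image of $J^\bj$ under the overlap array converges weakly to $\K^\bj_\pi$, for every $\bj$.
\end{prop}

\begin{proof}
We may assume that the sequence is convergent. We first check that the $\J^\bj$ are determined by $\pi$, by induction on $k$, starting from $\J^j(1)=\pi_j$. They are carried by the closed set of ultrametric arrays. On this set, for $s\le s'$,
\[
\{q_{i,k+1}>s\}\cap\{q_{i',k+1}>s'\}=\{q_{ii'}>s\}\cap\{q_{i',k+1}>s'\}.
\]
So the sets $B$ and $B\cap\{q_{i,k+1}>s\}$, where $B$ involves only the first $k$ particles, form a generating family that is stable under intersection. Their $\J^{\bj,+}$-measures are given in terms of $\J^\bj$ by Lemma \ref{basic}(ii) and \eqref{gg}. Then \eqref{rule} gives $\J^{\bj,l}$.

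It remains to check that the $\K^\bj_\pi$ satisfy the same three relations. Given a genealogy with $k$ leaves, let $\zeta$ be the measure on it equal to length measure on the edges plus a mass $(d_v-1)\lambda_v$ at each internal vertex. By \eqref{dens}, $K^{\bj,l}_\pi$ is obtained from $K^\bj_\pi$ by attaching the new leaf at a point of level $\lambda$ with weight
\[
\frac{\pi_l\,\ind_{\lambda<\beta_l}}{\bar\pi(\lambda)}\dd\zeta .
\]
Here $\hat q=s(\lambda)$. By regularity, $\lambda<\beta_m$ is equivalent to $s(\lambda)<s_m$. This proves \eqref{rule}.

Summing over $l$, the new leaf is attached according to $\zeta$. The $\zeta$-measure of the part of the tree above a point of an edge at level $\lambda$ equals
\[
\sum_{\text{leaves }m\text{ above this point}}\beta_{j_m}\;-\;\lambda .
\]
Indeed, this is clear on the edge of a leaf. If $v$ is the upper end of the edge, it follows by induction from $(\lambda_v-\lambda)+(d_v-1)\lambda_v-d_v\lambda_v=-\lambda$. Taking $\lambda=0$ gives the relation of Lemma \ref{basic}(ii). If $b(s)<\beta_{j_i}$, taking the point at level $b(s)$ on the lineage of $i$ gives \eqref{gg}, since $s(\Lambda)>s$ is equivalent to $\Lambda>b(s)$. If $b(s)\ge\beta_{j_i}$, both sides of \eqref{gg} vanish.
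\end{proof}

\subsection{Proof of Part (i) of Theorem \ref{thm2}}

We first identify $\pi^t$ as a function of $y$. Define, by downward recursion,
\[
\Psi_n(y)\de y_n,\qquad\Psi_j(y)\de\beta_j^{-1}\log\big(\e^{\beta_jy_j}+\e^{\beta_j\Psi_{j+1}(y)}\big),\qquad\pi^\infty\de\nabla\Psi_1 .
\]
This is the nested logit model of choice theory \cite{McF}. With $\alpha_j\de\e^{\beta_j(y_j-\Psi_j)}$, so that $\alpha_n=1$, we have $\pi^\infty_j=\alpha_j\prod_{m<j}(1-\alpha_m)$. In particular $\pi^\infty(y)$ is interior.

\begin{lem}\label{logit}
There are $y^t\in\R^n$ with $y^t_n=0$ such that $\pi^t(y^t+y)\to\pi^\infty(y)$ for all $y\in\R^n$.
\end{lem}

\begin{proof}
The function $y\mapsto\E[\max_j(M_j+y_j)]$ has gradient $\pi^t$ and differs from $\max_jy_j$ by a bounded amount, for fixed $t$. After subtracting $\pi^\infty(0)\cdot y$, it therefore attains its minimum on $\{y_n=0\}$. At a minimizer $y^t$ we have $\pi^t(y^t)=\pi^\infty(0)$.

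By Lemma \ref{basic}, the functions $\pi^t(y^t+\cdot)$ are uniformly Lipschitz. Let $\pi$ be a locally uniform subsequential limit. By Lemma \ref{basic}(ii) and Proposition \ref{limit}, on the open set where $\pi$ is interior it solves
\begin{equation}\label{ode}
\partial_l\pi_j=-K^{j,l}_\pi(1)=-\pi_j\pi_l\sum_{m\le j\wedge l}\frac{\beta_m-\beta_{m-1}}{\pi_{\ge m}}\quad(l\ne j),\qquad\sum_l\partial_l\pi_j=0,
\end{equation}
where $\beta_0\de0$ and $\pi_{\ge m}\de\sum_{i\ge m}\pi_i$.

The function $\pi^\infty$ also solves \eqref{ode}. Indeed, for $m\le l$ we have $\partial_l\Psi_m=\pi^\infty_l/\pi^\infty_{\ge m}$. Hence, for $m<l$,
\[
\partial_l\log\alpha_m=-\frac{\beta_m\pi^\infty_l}{\pi^\infty_{\ge m}},\qquad
\partial_l\log(1-\alpha_m)=\beta_m\pi^\infty_l\Big(\frac1{\pi^\infty_{\ge m+1}}-\frac1{\pi^\infty_{\ge m}}\Big).
\]
Summing gives the first equation for $l>j$, and the Hessian of $\Psi_1$ is symmetric. The second equation holds because $\pi^\infty$ is invariant under a common shift of the $y_j$.

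Along a ray from $0$, \eqref{ode} is an ordinary differential equation with smooth coefficients at interior points. As $\pi(0)=\pi^\infty(0)$ and $\pi^\infty$ stays interior, $\pi=\pi^\infty$.
\end{proof}

Discarding the unused temperatures, we may assume that each type $j$ occurs $k_j\ge1$ times in $\bj$. Let $c_\bj\de\prod_j\beta_j^{k_j-1}(k_j-1)!$, and let $f$ be a continuous function of the overlaps with values in $[0,1]$. Lemma \ref{basic}(i), the translation by $y^t$, Proposition \ref{limit} and Fatou's lemma give
\begin{equation}\label{fatou}
\liminf_{t\to\infty}\E[\G^\bj(f)]\ge c_\bj^{-1}\int_{\R^{n-1}}\K^\bj_{\pi^\infty(y)}(f)\dd y_1\cdots\mathrm dy_{n-1}.
\end{equation}
Let us compute the right side. For $m<n$, let $e_m\ge1$ be the number of edges of the genealogy that cross level $\beta_m$, not counting those that end at a leaf of type $m$. Thus $e_m=\sum_{j>m}k_j-\sum_{v:\lambda_v>\beta_m}(d_v-1)$, and
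\[
\prod_i\pi^\infty_{j_i}\prod_v\bar\pi^\infty(\lambda_v)^{1-d_v}=\prod_{m<n}\alpha_m^{k_m}(1-\alpha_m)^{e_m}.
\]
The change of variables $y_m\mapsto y_m-\Psi_{m+1}(y)$, $m<n$, is triangular with Jacobian $1$. It follows that $\prod_{m<n}\mathrm dy_m=\prod_{m<n}\mathrm d\alpha_m/(\beta_m\alpha_m(1-\alpha_m))$. Evaluating the beta integrals, we find that $c_\bj^{-1}\int K^\bj_{\pi^\infty(y)}\dd y$ has density
\begin{equation}\label{bs}
\frac1{\beta_n^{k_n-1}(k_n-1)!}\;\prod_{m<n}\frac{(e_m-1)!}{\beta_m^{k_m}(k_m+e_m-1)!}\;\prod_v(d_v-2)!\,\lambda_v^{d_v-2}.
\end{equation}

This is the density of the coalescent of Theorem \ref{thm2}. To see it, recall that with $N$ lineages the total merger rate is $N-1$. So nothing happens between levels $\lambda>\lambda'$ with probability $(\lambda'/\lambda)^{N-1}$. A given merger of $d$ lineages at level $\lambda$, leaving $N'=N-d+1$ lineages, has weight
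\[
(d-2)!\,\frac{(N'-1)!}{(N-1)!}\,\frac{\mathrm d\lambda}\lambda .
\]
In the product of these terms, $\lambda_v$ has exponent $d_v-2$, $\beta_m$ has exponent $-k_m$ for $m<n$, and $\beta_n$ has exponent $1-k_n$. The ratios of factorials telescope between successive entry levels. This gives \eqref{bs}.

In particular \eqref{bs} is a probability density. Applying \eqref{fatou} to $f$ and to $1-f$ completes the proof.\qed

\subsection{Proof of Part (ii) of Theorem \ref{thm2} and of Corollary \ref{cor}}

Put $F_1\de0$, $F_{j+1}\de F_j+\beta_{j+1}^{-1}\log S_j$ and $M^\infty_j\de F_j+\Gamma_j/\beta_j$, with the $\Gamma_j$ independent of the $S_j$. Integrating out $S_{n-1},\dots,S_1$ in turn, we obtain
\[
\mathbb P\Big(\max_j(M^\infty_j+y_j)\le x\Big)=\E\exp\Big(-\sum_j\e^{\beta_j(F_j+y_j-x)}\Big)=\exp\big(-\e^{\beta_1(\Psi_1(y)-x)}\big).
\]
So $\E[\max_j(M_j^\infty+y_j)]-\Psi_1(y)$ is constant. Differentiating, $\pi^\infty_n(y)$ is the probability that $M^\infty_j-M_n^\infty<y_n-y_j$ for all $j<n$. Likewise, $\pi^t_n(y^t+y)$ is the probability that $M_j+y^t_j-M_n<y_n-y_j$ for all $j<n$. Lemma \ref{logit} therefore shows that
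\[
(M_j+y^t_j-M_n)_{j<n}\xrightarrow[t\to\infty]{\mathrm{(d)}}(M^\infty_j-M^\infty_n)_{j<n}.
\]
The Gumbel variables in \eqref{defM} are independent of the BBM, and their characteristic function never vanishes. We may thus remove them from both sides. Taking successive differences gives Part (ii), with $\kappa_j(t)=\e^{\beta_{j+1}(y^t_{j+1}-y^t_j)}$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Two lineages entering at $\beta$ and $\beta'$ merge at a uniform level in $(0,\beta)$. The image of this level under $s(\cdot)$ has law $\mu_\beta$, which proves the first claim.

For the second, we use the transition law of the Bolthausen--Sznitman coalescent \cite{BS,Pit}. To run it from level $\lambda$ to level $\lambda'<\lambda$, draw a Poisson--Dirichlet sequence of parameters $(\lambda'/\lambda,0)$, give the lineages i.i.d.\ labels with this law, and merge those with equal labels. By Theorem \ref{thm2}(i), the $k$-th moment of $\G_{\beta,t}\otimes\G_{\beta',t}(q_t>a)$ converges to the probability that $k$ pairs, each with one lineage entering at $\beta$ and one at $\beta'$, have all merged by level $b(a)$. Apply the transition law from $\beta'$ to $\beta$ and then from $\beta$ to $b(a)$. This probability equals $\E[(\sum_mV'_mV_{I_m})^k]$.
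\end{proof}

\appendix
\section{Appendix}

\subsection{The path of a Gibbs sample}\label{aLLN}

We prove Proposition \ref{LLN}. The value of the free energy found along the way is the one known for the CREM \cite{BK}.

For a function $\vartheta$ of bounded variation on $[0,1)$, put
\[
L^\vartheta_u(r)\de\int_0^r\vartheta(r'/t)\dd x_u(r')-t\int_0^{r/t}\big(1+\tfrac12\vartheta^2\sigma^2\big),\qquad
\Delta_\vartheta(s)\de\int_0^s\big(\tfrac12\vartheta^2\sigma^2-1\big).
\]
The sum $\sum_{u\in\N_r}\e^{L^\vartheta_u(r)}$ is a martingale of mean one. By the many-to-one lemma, the path of a particle weighted by $\e^{L^\vartheta_u(t)}$ is Gaussian with drift $\vartheta\sigma^2$. Under this law, $L^\vartheta(r)-t\Delta_\vartheta(r/t)$ is a centered martingale with variance $O(t)$.

Let $\lambda\de b\wedge\beta$ and $\Delta\de\Delta_\lambda$. The function $\hat A$ is affine on each component of $\{A<\hat A\}$, so $\lambda$ increases only where $A=\hat A$. An integration by parts gives
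\[
\Delta(s)=\tfrac12\lambda(s-)^2\,(A-\hat A)(s)+\int_0^s\big(\tfrac12\lambda^2\hat A'-1\big)\le0,
\]
with equality if $A(s)=\hat A(s)$ and $s\le s(\beta)$. Write $\beta/\lambda(s)=1+\nu((s,1])$, where $\nu$ is a finite measure on $(0,1]$. It is carried by such points $s$, so $\int\Delta\dd\nu=0$.

\emph{Upper bound.} Writing $\beta\dd x_u=(\beta/\lambda)\lambda\dd x_u$, we get
\[
\beta x_u(t)=t\mathsf f+L^\lambda_u(t)+\int L^\lambda_u(st)\,\nu(\mathrm ds),
\]
where
\[
\mathsf f\de\int_0^1\frac\beta\lambda\big(1+\tfrac12\lambda^2\sigma^2\big)=\beta\int_0^1\lambda\sigma^2-\Delta(1)-\int\Delta\dd\nu=\beta\int_0^1\lambda\sigma^2-\Delta(1).
\]
By Doob's inequality, $L^*\de\sup_{u,r}L^\lambda_u(r)$ satisfies $\mathbb P(L^*>z)\le\e^{-z}$. Let $\mathcal B$ be the set of $u\in\N_t$ with $|x_u(at)/t-\int_0^a\lambda\sigma^2|>\eps$. Then
\begin{equation}\label{bad}
\G_{\beta,t}(\mathcal B)\le\e^{\nu((0,1])L^*}\,\frac{\e^{t\mathsf f}}{Z_{\beta,t}}\sum_{u\in\mathcal B}\e^{L^\lambda_u(t)},
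\end{equation}
and the last sum has expectation at most $2\e^{-\eps^2t/(2A(1))}$.

\emph{Lower bound.} Fix $\eta\in(0,1)$ and take $\vartheta\de(1-\eta)\lambda\ind_{[\eta,1)}$. Since $\Delta\le0$, we have $\Delta_\vartheta(s)\le-\eta s$ for all $s$. Call $u\in\N_t$ good if
\[
\sup_{r\le t}|L^\vartheta_u(r)-t\Delta_\vartheta(r/t)|\le\eta^2t/2\qquad\text{and}\qquad\Big|x_u(t)-t\int_0^1\vartheta\sigma^2\Big|\le\eta t .
\]
As $L_u^\vartheta(r)=-r$ for $r\le\eta t$, a good particle satisfies $L^\vartheta_u(r)\le-\eta r/2$ for all $r$. Let $W\de\sum_{u\text{ good}}\e^{L^\vartheta_u(t)}$, so that $\E[W]\to1$.

Fix $R>0$ and condition on the process up to time $R$. The conditional mean of $W$ is at most $\e^{-R}|\N_R|$, which has mean one, so it tends to this variable in $L^1$. Only pairs with a common ancestor at time $R$ contribute to the conditional variance. Its expectation is therefore at most
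\[
2\int_R^t\E\Big[\sum_{v\in\N_r}\e^{2L^\vartheta_v(r)}\ind_{L^\vartheta_v(r)\le-\eta r/2}\Big]\dd r+\e^{-\eta t/2}\le\frac4\eta\,\e^{-\eta R/2}+\e^{-\eta t/2}.
\]
As $R\to\infty$, $\e^{-R}|\N_R|$ converges in law to an exponential variable. Hence $\mathbb P(W\ge\e^{-\eta t})\to1$. On this event,
\[
\frac1t\log Z_{\beta,t}\ge\beta\int_0^1\vartheta\sigma^2-\Delta_\vartheta(1)-\beta\eta-\frac{\eta^2}2-\eta ,
\]
and the right side tends to $\mathsf f$ as $\eta\to0$.

Inserting this in \eqref{bad} shows that $\G_{\beta,t}(\mathcal B)\to0$ in probability. Finally, $\max_u|x_u(at)|/t$ is bounded in $L^2$ for $t\ge1$ by a union bound, so the convergence holds in $L^1$.\qed

\subsection{Estimates on the F-KPP equation}\label{aKPP}

We prove Proposition \ref{front}. The lower bound in (i) is a steepness estimate in the tradition of \cite{KPP}, and (iii) is an instance of the total positivity of one-dimensional diffusions \cite{KM}.

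We use the following maximum principle. Let $z$ be bounded and regular enough for It\^o's formula, and let $V$ be continuous and bounded above. If $\cL z+Vz\le0$ and $z(t,\cdot)\ge0$, then $z\ge0$. Indeed, $\e^{\int V}z(r,x-B_r)$ is then a bounded local supermartingale.

Put $\ell\de\log(1/w)$ and $\bar\sigma\de\sup\sigma$. Choose $c>0$ with
\[
2c\le\beta_1,\qquad12\bar\sigma^2c^2\le1,\qquad4\bar\sigma^2\beta_nc\le1 .
\]
At time $r=t$, the functions $T_j=\e^{\beta_j(y_j-x)}$ are deterministic, $\ell=T$ and $p_j=\beta_jT_jw$.

\emph{Upper bounds.} With expectations taken for the process started at time $r$, Jensen's inequality gives $p\le\beta_n\E[T\e^{-T}]\le\beta_nw\ell\le\beta_n\bw$. Differentiating $p_j=\E[\beta_jT_j\e^{-T}]$ gives $\partial_xp_j\ge-\beta_jp_j$, so $\theta_j\le\beta_n$.

\emph{Lower bound in (i).} Let $G\de c(w-w^3)=cw\bw(1+w)$ and $z\de p-G$. At time $t$ we have $p\ge\beta_1w\ell\ge G$. By \eqref{kpp},
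\[
\cL z=(1-2w)z-c\,w^2\bw^2+3\sigma^2c\,w\,p^2 .
\]
Write $p^2=G^2+z(p+G)$ and put $V\de2w-1-3\sigma^2cw(p+G)\le1$. Since $G\le2cw\bw$,
\[
\cL z+Vz=-c\,w^2\bw^2+3\sigma^2c\,w\,G^2\le-c\,w^2\bw^2(1-12\bar\sigma^2c^2)\le0 .
\]
Hence $p\ge G\ge cw\bw$.

\emph{Lower bound in (ii).} Let $z\de-\partial_xp_j-(c-4\beta_n\ell)p_j$, which is bounded. At time $t$ we have $\theta_j=\beta_j-\sum_i\beta_iT_i\ge\beta_1-\beta_n\ell$, so $z(t,\cdot)\ge0$. From \eqref{kpp},
\[
\cL\,\partial_xp_j=(1-2w)\partial_xp_j-2pp_j,\qquad\cL\ell=-\bw+\frac{\sigma^2p^2}{2w^2},\qquad\partial_x\ell=-\frac pw .
\]
With $V\de2w-1-4\beta_n\sigma^2p/w\le1$, these give
\[
\cL z+Vz=p_j\Big[2p-4\beta_n\bw+4\beta_n\sigma^2\,\frac pw\Big(\frac p{2w}+c-4\beta_n\ell\Big)\Big].
\]
Since $p/w\le\beta_n\ell$, the inner parenthesis is at most $c-2\beta_n\ell$. It can be positive only if $\ell\le1$, and then $\ell\le2\bw$. So the last term in the bracket is at most $8\bar\sigma^2\beta_n^2c\,\bw\le2\beta_n\bw$. As $p\le\beta_n\bw$, the bracket is non-positive, and $z\ge0$.

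\emph{Proof of (iii).} For $x\le x'$, let
\[
\Phi(r,x,x')\de p_j(r,x')p_l(r,x)-p_j(r,x)p_l(r,x').
\]
It is bounded and vanishes on the diagonal. It is non-negative at $r=t$, where $p_j/p_l$ is proportional to $\e^{(\beta_l-\beta_j)x}$. By \eqref{kpp} it solves
\[
\partial_r\Phi+\tfrac12\sigma^2(\partial_x^2+\partial_{x'}^2)\Phi+\big(2w(r,x)+2w(r,x')-2\big)\Phi=0 .
\]
The Feynman--Kac formula for two independent paths, stopped when they meet, gives $\Phi\ge0$.\qed

\begin{thebibliography}{99}\small
\bibitem{AL} P.~M. Aronow and P.~Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442, 2026.
\bibitem{BLG} J.~Bertoin and J.-F. Le Gall. The Bolthausen--Sznitman coalescent and the genealogy of continuous-state branching processes. \emph{Probab. Theory Related Fields}, 117, 2000.
\bibitem{BS} E.~Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.}, 197, 1998.
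\bibitem{Bon} B.~Bonnefont. The overlap distribution at two temperatures for the branching Brownian motion. arXiv:2201.01269, 2022.
\bibitem{BPZ} B.~Bonnefont, M.~Pain and O.~Zindy. Branching Brownian motion versus Random Energy Model in the supercritical phase: overlap distribution and temperature susceptibility. arXiv:2404.02888, 2024.
\bibitem{BK} A.~Bovier and I.~Kurkova. Derrida's generalized random energy models. II. Models with continuous hierarchies. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 40, 2004.
\bibitem{BK4} A.~Bovier and I.~Kurkova. Derrida's generalized random energy models 4: continuous state branching and coalescents. Preprint mp\_arc 03-247, 2003.
\bibitem{CP13} W.-K. Chen and D.~Panchenko. An approach to chaos in some mixed $p$-spin models. \emph{Probab. Theory Related Fields}, 157, 2013.
\bibitem{CP17} W.-K. Chen and D.~Panchenko. Temperature chaos in some spherical mixed $p$-spin models. \emph{J. Stat. Phys.}, 166, 2017.
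\bibitem{DM} B.~Derrida and P.~Mottishaw. One step replica symmetry breaking and overlaps between two temperatures. \emph{J. Phys. A}, 54, 2021.
\bibitem{DS} B.~Derrida and H.~Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.}, 51, 1988.
\bibitem{FZ} M.~Fang and O.~Zeitouni. Slowdown for time inhomogeneous branching Brownian motion. \emph{J. Stat. Phys.}, 149, 2012.
\bibitem{KM} S.~Karlin and J.~McGregor. Coincidence probabilities. \emph{Pacific J. Math.}, 9, 1959.
\bibitem{KPP} A.~Kolmogorov, I.~Petrovsky and N.~Piscounov. \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique. \emph{Bull. Univ. \'Etat Moscou}, A1, 1937.
\bibitem{Kur} I.~Kurkova. Temperature dependence of the Gibbs state in the random energy model. \emph{J. Stat. Phys.}, 111, 2003.
\bibitem{MZ} P.~Maillard and O.~Zeitouni. Slowdown in branching Brownian motion with inhomogeneous variance. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 52, 2016.
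\bibitem{McF} D.~McFadden. Modelling the choice of residential location. In \emph{Spatial Interaction Theory and Planning Models}. North-Holland, 1978.
\bibitem{McK} H.~P. McKean. Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.}, 28, 1975.
\bibitem{Neveu} J.~Neveu. A continuous-state branching process in relation with the GREM model of spin glass theory. Rapport interne 267, \'Ecole Polytechnique, 1992.
\bibitem{PZ} M.~Pain and O.~Zindy. Two-temperatures overlap distribution for the 2D discrete Gaussian free field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 57, 2021.
\bibitem{Pan} D.~Panchenko. Chaos in temperature in generic $2p$-spin models. \emph{Comm. Math. Phys.}, 346, 2016.
\bibitem{Pit} J.~Pitman. Coalescents with multiple collisions. \emph{Ann. Probab.}, 27, 1999.
\bibitem{Riz} T.~Rizzo. Ultrametricity between states at different temperatures in spin-glasses. \emph{Eur. Phys. J. B}, 29, 2002.
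\bibitem{SM} M.~Sasaki and O.~C. Martin. Temperature chaos in a replica symmetry broken spin glass model: a hierarchical model with temperature chaos. arXiv:cond-mat/0206316, 2002.
\bibitem{Sub} E.~Subag. The geometry of the Gibbs measure of pure spherical spin glasses. \emph{Invent. Math.}, 210, 2017.
\bibitem{Sub2} E.~Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.}, 74, 2021.
\end{thebibliography}

\end{document}
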